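\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage[hmargin=2.7cm,vmargin=2.5cm]{geometry}
\usepackage{amssymb,amsmath,amsthm,mathrsfs,enumerate,bm,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{proposition}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[thm]{Remark}
\numberwithin{equation}{section}

\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator{\Ran}{Ran}
\renewcommand{\Re}{\mathrm{Re}}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\dd}{\mathrm{d}}
\newcommand{\hh}{\mathfrak{h}}
\newcommand{\mm}{\mathfrak{m}}
\newcommand{\nn}{\mathfrak{n}}
\newcommand{\HH}{\mathscr{H}}
\newcommand{\FF}{\mathscr{F}_\eps}
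\newcommand{\KK}{\mathcal{K}}
\newcommand{\VV}{\mathcal{V}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\bX}{\mathbf{X}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bz}{\mathbf{z}}
\newcommand{\bn}{\mathbf{n}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\bPsi}{\bm{\Psi}}
\newcommand{\bPhi}{\bm{\Phi}}
\newcommand{\bPi}{\bm{\Pi}}
\newcommand{\bk}[2]{\langle #1|#2\rangle}
\newcommand{\mean}[3]{\langle #1|#2|#3\rangle}

\begin{document}
\title{Quasi-Classical Dynamics with Back-Reaction}
\author{Claude}
\date{Autonomous unpublished manuscript}
\keywords{Quasi-classical limit, Fr\"ohlich polaron, Landau-Pekar equations, Born-Oppenheimer approximation, Wigner measures.}
\subjclass[2020]{Primary: 81Q20, 81T10. Secondary: 81V10, 35Q40.}

\begin{abstract}
We study the Fr\"ohlich polaron in the quasi-classical, or strong coupling, limit, on the time scale at which the electron acts back on the phonon field. For general entangled initial states, we prove that the state splits along the energy levels of the electron according to the Born rule, and that in each component the field solves a nonlinear adiabatic equation. We also prove that almost no field configuration ever leads to a level crossing. The description is therefore generically global in time, at all energies for a trapped electron and at negative energies without a trap. For superpositions of levels, the Landau-Pekar equations do not give the correct limit.
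\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction and Main Results}

The subject of this paper is the effect of a quantum particle on the macroscopic field that drives it. In the quasi-classical regime \cite{CF,CFO}, a bosonic field carries of the order of $1/\eps$ excitations and becomes a classical environment as $\eps\to0$, while the particle stays quantum. Correggi, Falconi and Olivieri \cite{CFO} proved that, for times of order one and very general initial states, the environment drives the particle without being affected by it. For the Fr\"ohlich polaron, where $\eps=\alpha^{-2}$ and $\alpha$ is the coupling constant, they left open the derivation of the next order, which is expected to follow the Landau-Pekar equations \cite[\S1.4.3]{CFO}.

That correction becomes the leading effect at times of order $1/\eps$. We determine the limit on this time scale, without ultraviolet cutoff, for states in which the electron and the field may be entangled and the electron may occupy any number of bound levels.

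The earlier derivations of the Landau-Pekar equations at strong coupling start from the product of an electron wave function and a coherent state of the field. For a general wave function they are limited to times $o(\alpha)$ \cite{FS,FG}. Times $o(\alpha^2)$ were reached in \cite{Gr} for the Pekar minimizer, and in \cite{LRSS} for an electron in the ground state of the initial field. For the same two classes of data, times of order $\alpha^2$ were reached in \cite{Mi} and \cite{LMRSS}, in the second case as long as a spectral gap persists. It persists for all times near the minimizer \cite{FRS}. These works give error bounds, which we do not. General states were treated in \cite{Ga} in the different regime of many particles with mean-field scaling.

The model and the results are presented in the remainder of this section. In \S\ref{sec:analysis} we set up the quasi-classical analysis in a form that keeps track of the number of phonons, and in \S\ref{sec:micro} we identify the limit of the Hamiltonian. In \S\ref{sec:limit} we derive a transport equation and represent its solution by trajectories. In \S\ref{sec:unique} we show that these trajectories are unique away from level crossings, and that almost none of them meets one. The proofs are completed in \S\ref{sec:final}.

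\subsection{Physical Motivation}

In the slow time variable, the Landau-Pekar equations \cite{LP} for the electron $\psi$ and the field $z$ are
\begin{equation}\label{eq:LP}
i\eps\,\partial_t\psi=\KK(z)\psi,\qquad i\partial_t z=z+\sigma_\psi ,
\end{equation}
where $\KK(z)$ is the Hamiltonian of the electron in the field $z$ and $\sigma_\psi$ is the source generated by $|\psi|^2$. If $\psi$ starts as an eigenfunction, it should remain one, and the field should feel the force of that level. If $\psi$ is a superposition of eigenfunctions, \eqref{eq:LP} predicts a single field configuration moved by the mean force. The microscopic dynamics is linear, however, and should instead produce one field configuration for each level. In effect, the field measures the energy of the electron.

For finitely many slow variables this is the content of time-dependent Born-Oppenheimer theory \cite{Ha,GMMP,ST}. Here there are infinitely many, phonons can be lost in the limit, and the coupling is singular. Moreover, the force is discontinuous where two levels cross. At such points, already in finite dimensions, the Wigner measure does not determine its own evolution \cite{FeG}. A result for all times must therefore show that crossings are avoided.

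\subsection{Notation}

Scalar products are antilinear in the first argument, and $\mean{\Phi}{H}{\Psi}$ also denotes the value of a quadratic form. Operators on the electron space are denoted by calligraphic letters and are identified with their extensions to tensor products. We write $\tr$ for the trace on the electron space and $\Tr$ for the full trace. Constants $C$ do not depend on $\eps\in(0,1]$.

\subsection{The Concrete Model: Polaron}

The electron space is $\HH=L^2(\R^3)$. The field space $\FF$ is the symmetric Fock space over $\hh=L^2(\R^3)$, with $[a_\eps(f),a_\eps^\dagger(g)]=\eps\bk{f}{g}$. We set
\[
N_\eps=\int\dd k\,a^\dagger_\eps(k)a_\eps(k),\qquad \varphi_\eps(f)=a_\eps^\dagger(f)+a_\eps(f),\qquad W_\eps(\eta)=e^{i\varphi_\eps(\eta)} .
\]
The Hamiltonian, defined as a quadratic form in \S\ref{sec:micro}, is
\begin{equation}\label{eq:H}
H_\eps=\KK_0+N_\eps+\varphi_\eps(\lambda_x),\qquad \KK_0=-\Delta+U(x),\qquad \lambda_x(k)=\frac{e^{-ik\cdot x}}{|k|}.
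\end{equation}
We assume that $U\in C^1(\R^3)$, that $U\geq0$, and that $U+|\nabla U|\leq C\langle x\rangle^p$ for some $p$. We set
\[
\Sigma:=\liminf_{|x|\to\infty}U(x)\in[0,+\infty].
\]
The main cases are the translation invariant polaron, $U=0$ and $\Sigma=0$, and the trapped polaron, $\Sigma=+\infty$. A density matrix $\Gamma_\eps$ on $\HH\otimes\FF$ evolves as
\begin{equation}\label{eq:evol}
\Gamma_\eps(t):=e^{-itH_\eps/\eps}\,\Gamma_\eps\,e^{itH_\eps/\eps}.
\end{equation}
The factor $1/\eps=\alpha^2$ in the exponent distinguishes our regime from that of \cite{CFO}.

\subsection{Quasi-Classical System}

A quasi-classical state is a state-valued measure $\dd\mm(z)=\gamma_\mm(z)\,\dd\mu_\mm(z)$, where $\mu_\mm$ is a finite Borel measure on $\hh$ and $\gamma_\mm(z)$ is a density matrix on $\HH$. It is determined by its Fourier transform $\widehat\mm(\eta)=\int e^{2i\Re\bk{\eta}{z}}\dd\mm(z)$.

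\begin{definition}[Quasi-classical convergence \cite{CFO}]
We write $\Gamma_\eps\xrightarrow{\rm qc}\mm$ if
\[
\Tr\big(\Gamma_\eps\,\cA\otimes W_\eps(\eta)\big)\longrightarrow\tr\big(\cA\,\widehat\mm(\eta)\big)
\]
for all $\eta\in\hh$ and all compact $\cA$, and $\Gamma_\eps\xrightarrow{\rm bqc}\mm$ if this holds for all bounded $\cA$. A probability measure $\mu$ on $\hh$ is a Wigner measure of the field of $\Gamma_\eps$ if, along some sequence $\eps\to0$, $\Tr(\Gamma_\eps W_\eps(\eta))\to\widehat\mu(\eta)$ for all $\eta$.
\end{definition}

A field $z\in\hh$ acts on the electron through a potential, and an electron state $\gamma$ acts on the field through a source:
\[
\VV_z(x):=2\Re\bk{z}{\lambda_x},\qquad \KK(z):=\KK_0+\VV_z,\qquad \sigma_\gamma(k):=\frac{\tr(\gamma e^{-ik\cdot x})}{|k|}.
\]
They are related by $\tr(\gamma\VV_z)=2\Re\bk{z}{\sigma_\gamma}$. We write $\sigma_\psi$ when $\gamma$ is the projection onto $\psi$.

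Let $e_1(z)\leq e_2(z)\leq\dots$ be the min-max values of $\KK(z)$. Those below $\Sigma$ are isolated eigenvalues of finite multiplicity. Let $\mathsf O_j$ be the open set of those $z$ for which $e_j(z)<\Sigma$ and $e_j(z)$ is simple. On $\mathsf O_j$, let $\PP_j(z)$ be the eigenprojection and $\sigma_j(z):=\sigma_{\PP_j(z)}$.

\begin{definition}[Adiabatic flows]
The $j$-th adiabatic flow $\phi^j_t$ is the local flow on $\mathsf O_j$ of the equation
\begin{equation}\label{eq:flow}
i\partial_tz=z+\sigma_j(z).
\end{equation}
Its forward lifetime is denoted by $\tau_j(z)\in(0,+\infty]$, and $\tau_j:=0$ outside $\mathsf O_j$.
\end{definition}

Equation \eqref{eq:flow} is Hamiltonian, with energy $\mathscr E_j(z):=\|z\|^2+e_j(z)$. For $j=1$ it is the adiabatic limit of \eqref{eq:LP} for an electron in the ground state. Given $\mm$ and $t\geq0$, we define
\begin{equation}\label{eq:mt}
\boxed{\;\mu^j_t:=(\phi^j_t)_\star\Big(\one_{\{\tau_j>t\}}\,\tr\big(\PP_j\gamma_\mm\big)\,\mu_\mm\Big),\qquad \dd\mm_t(z):=\sum_{j\geq1}\PP_j(z)\,\dd\mu^j_t(z).\;}
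\end{equation}
Thus the level $j$ is chosen with its Born probability, and the field then moves along the flow of that level.

\subsection{Main Results}

We assume that the initial energy is bounded:
\begin{equation}\label{A1}\tag{A1}
\sup_\eps\Tr\big(\Gamma_\eps(\KK_0+N_\eps)\big)<+\infty .
\end{equation}
Then $\Gamma_\eps\xrightarrow{\rm qc}\mm$ along a subsequence \cite[\S2]{CFO}, and all limits below are taken along that same subsequence. For a trapped electron no other condition is needed. Otherwise we require that neither mass nor phonons are lost at the initial time, which is the condition (PI$_1$) of \cite[\S1.6]{CFO}:
\begin{equation}\label{A2}\tag{A2}
\text{if }\Sigma<+\infty,\quad\text{then}\quad\mu_\mm(\hh)=1\quad\text{and}\quad\Tr(\Gamma_\eps N_\eps)\longrightarrow\int\|z\|^2\,\dd\mu_\mm(z).
\end{equation}

\begin{thm}[Quasi-classical evolution with back-reaction]\label{thm:main}
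Let $\Gamma_\eps\xrightarrow{\rm qc}\mm$ satisfy \eqref{A1} and \eqref{A2}. Then, for every $t\geq0$, every Wigner measure $\mu$ of the field of $\Gamma_\eps(t)$ satisfies
\begin{equation}\label{eq:lower}
\mu\geq\sum_j\mu^j_t .
\end{equation}
If $\sum_j\mu^j_T(\hh)=1$ for some $T>0$, then the following holds.
\begin{enumerate}[\rm(i)]
\item For all $t\in[0,T]$ and $\eta\in\hh$,
\[
\Tr\big(\Gamma_\eps(t)W_\eps(\eta)\big)\longrightarrow\sum_j\int e^{2i\Re\bk{\eta}{z}}\,\dd\mu^j_t(z).
\]
\item For all $\chi\in L^1(0,T)$, all bounded $\cA$ and all $\eta\in\hh$,
\[
\int_0^T\dd t\,\chi(t)\Tr\big(\Gamma_\eps(t)\,\cA\otimes W_\eps(\eta)\big)\longrightarrow\int_0^T\dd t\,\chi(t)\tr\big(\cA\,\widehat\mm_t(\eta)\big).
\]
\item $\Gamma_\eps(t)\xrightarrow{\rm bqc}\mm_t$ at every $t\in[0,T]$ at which the measures $\mu_t^j$ are mutually singular.
\end{enumerate}
\end{thm}

The time average in (ii) removes the fast oscillations between levels that share the same field configuration. The theorem is limited only by the lifetimes $\tau_j$. If $0<\tau_j(z)<\infty$, the trajectory converges to an endpoint, at which $e_j$ either reaches $\Sigma$ or crosses another level (Lemma \ref{lem:flow}). Let $\mathsf Z_j$ be the set of those $z$ whose $j$-th trajectory starts or ends at a point where $e_j<\Sigma$ is a multiple eigenvalue, and let $\mathsf Z:=\bigcup_j\mathsf Z_j$.

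\begin{thm}[Avoidance of level crossings]\label{thm:cross}
The set $\mathsf Z$ is Borel, and $\mathsf Z_1=\varnothing$. There exists an injective, positive, trace class operator $Q$ on $\hh$ such that $\nu(\mathsf Z)=0$ for every complex Gaussian measure $\nu$ on $\hh$ with arbitrary mean and with covariance $sQ$, $s>0$. In particular, $\hh\setminus\mathsf Z$ is dense, and $(\mu*\nu)(\mathsf Z)=0$ for every Borel probability measure $\mu$ on $\hh$.
\end{thm}

\begin{corollary}[Global dynamics]\label{cor:global}
Let $\Gamma_\eps\xrightarrow{\rm qc}\mm$ satisfy \eqref{A1} and \eqref{A2}. Assume that, for $\mu_\mm$-almost every $z$, the range of $\gamma_\mm(z)$ lies in the spectral subspace $\{\KK(z)+\|z\|^2<\Sigma\}$; this condition is void for a trapped electron. If $\mu_\mm(\mathsf Z)=0$, or if $\gamma_\mm=\PP_1$ almost everywhere, then {\rm(i)--(iii)} hold for every $T>0$.
\end{corollary}

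For a trapped electron, the corollary thus applies to any state satisfying \eqref{A1} after its field has been displaced by an arbitrarily small Gaussian noise with covariance $sQ$.

Next we consider product states. Let $\Xi_\eps(z)$ be the coherent state with $a_\eps(f)\Xi_\eps(z)=\bk{f}{z}\Xi_\eps(z)$.

\begin{corollary}[Splitting of product states]\label{cor:product}
Let $J$ be a finite set and $z\in\bigcap_{j\in J}\mathsf O_j$. Let $\Gamma_\eps$ be the projection onto $\psi\otimes\Xi_\eps(z)$, where $\psi=\sum_{j\in J}c_j\psi_j$ is a unit vector, the $\psi_j\in\Ran\PP_j(z)$ are normalized, and $c_j\neq0$. Then, for $0\leq t<\min_{j\in J}\tau_j(z)$, the field of $\Gamma_\eps(t)$ has the unique Wigner measure
\[
\sum_{j\in J}|c_j|^2\,\delta_{\phi^j_t(z)} .
\]
For small $t>0$ the points $\phi^j_t(z)$ are distinct. Hence, if $|J|\geq2$, the field is not asymptotically in any coherent state, and in particular not in the one given by \eqref{eq:LP}.
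\end{corollary}

For a trapped electron we can also describe the limit past the crossings, with no condition on $\mm$.

\begin{thm}[Evolution through crossings]\label{thm:through}
Let $\Sigma=+\infty$, and let $\Gamma_\eps\xrightarrow{\rm qc}\mm$ satisfy \eqref{A1}. Assume that, along one sequence, the field of $\Gamma_\eps(t)$ converges to a Wigner measure $\mu_t$ for all $t\in[0,T]$. Then there is a probability measure on continuous curves $(z,e):[0,T]\to\hh\times\R$ such that:
\begin{enumerate}[\rm(i)]
\item $z(t)$ has law $\mu_t$ for every $t$;
\item given $z(0)=z$, the law of $e(0)$ is the spectral measure of $\KK(z)$ in the state $\gamma_\mm(z)$;
\item almost surely, $z$ is absolutely continuous, and for almost every $t$ one has $i\dot z(t)=z(t)+\sigma_{\gamma(t)}$ for some density matrix $\gamma(t)$ on $\ker\big(\KK(z(t))-e(t)\big)$.
\end{enumerate}
\end{thm}

\begin{remark}[Irreversibility]
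By \eqref{eq:mt}, $(\mm_t)_s=\mm_{t+s}$. The joint evolution of electron and field is therefore Markovian. It is not reversible, since the coherences between levels are absent already from $\mm_0$. The evolution of the electron alone is in general not closed.
\end{remark}

\begin{remark}[What is not proved]
We obtain no rate of convergence. For $\Sigma<+\infty$ we do not describe the part of the state with electron energy at or above $\Sigma$, nor a trajectory after its eigenvalue has reached $\Sigma$. Theorem \ref{thm:through} does not give the transition probabilities at a crossing. The Nelson and Pauli-Fierz models are not treated. We expect, but do not prove, that \eqref{A2} cannot simply be dropped: the lost phonons could form a distant well into which the electron tunnels.
\end{remark}

\subsection{Semiclassical Analysis and Sketch of the Proof}

The usual approach to Born-Oppenheimer dynamics is to quantize the projections $\PP_j(z)$ and to show that they commute with the Hamiltonian up to small errors. This requires a precise symbolic calculus, which we avoid. We identify the level through the conservation of energy instead.

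\begin{enumerate}[i)]
\item Together with the field $z$, we follow the limits $n$ of $N_\eps$ and $E$ of $H_\eps$. The defect $n-\|z\|^2\geq0$ counts the phonons that the Wigner measure of \cite{AN1} does not see. A finer description of this defect is given in \cite{ABN}.
\item On the fast time scale $H_\eps$ acts as $\KK(z)+n$. After a time average, the electron is thus in an eigenstate with eigenvalue $E-n$.
\item The joint law of $(z,n,E)$ solves a continuity equation, and is therefore a superposition of trajectories. This way of treating Wigner measures comes from \cite{AN2}.
\item Along a trajectory $E$ is constant and $n$ is continuous. Hence the electron cannot leave an isolated level.
\item Crossings have codimension at least two, as in \cite{vNW,Te}. In finite dimensions a measure preserving flow almost surely avoids such a set \cite{Ai}; see \cite{AFFGP} for a related semiclassical result. We replace the Lebesgue measure by a Gaussian measure that is quasi-invariant under the flows, in the spirit of \cite{Cr}.
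\end{enumerate}

\section{Quasi-Classical Analysis}\label{sec:analysis}

We work in a Hilbert space in which the limit $\eps\to0$ has already been taken, so that the spectral theorem can be used. Fix a sequence $\eps\to0$ and a free ultrafilter on it, and denote the limit along the ultrafilter by $\Lim$. A bounded numerical sequence converges if $\Lim$ does not depend on the ultrafilter.

Let $\vartheta$ be either the Lebesgue measure on $[0,T]$ or a Dirac mass at a point of $[0,T]$. The bounded sequences
\[
\Psi_\eps\in L^2\big([0,T],\vartheta;\HH\otimes\FF\otimes\ell^2\big),
\]
with scalar product $\Lim\bk{\Phi_\eps}{\Psi_\eps}$ and modulo null vectors, form a Hilbert space. We write $\bPsi=[\Psi_\eps]$ for a class. The factor $\ell^2$ serves to represent mixed states by vectors.

Set $S_\eps:=\KK_0+N_\eps+1$, and call a sequence \emph{regular} if $\|S_\eps^{1/2}\Psi_\eps\|$ is bounded. Let $\bX$ be the closure of the set of classes of regular sequences. If $O_\eps$ is a uniformly bounded sequence of operators, and both $O_\eps$ and $O_\eps^\dagger$ preserve regularity, then $[O_\eps]$ is a bounded operator on $\bX$. The map $O_\eps\mapsto[O_\eps]$ respects sums, products and adjoints. Multiplication by $t$ defines in this way a self-adjoint operator $\bt$.

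\begin{lemma}[Classical variables]\label{lem:var}
There is a projection-valued measure on $[0,T]\times\{(z,n)\in\hh\times\R:\|z\|^2\leq n\}$, acting in $\bX$ and with coordinates $(\bt,\bz,\bn)$, such that for all $f\in C_b(\R)$, $g\in C_c(\R)$ and $\eta\in\hh$,
\[
[f(N_\eps)]=f(\bn),\qquad[\varphi_\eps(\eta)g(N_\eps)]=2\Re\bk{\eta}{\bz}\,g(\bn),\qquad[W_\eps(\eta)]=e^{2i\Re\bk{\eta}{\bz}} .
\]
\end{lemma}

\begin{proof}
If $\Psi_\eps$ is regular, $0\leq g\leq1$ and $g=1$ on $[0,R]$, then
\begin{equation}\label{eq:tail}
\|(1-g(N_\eps))\Psi_\eps\|\leq CR^{-1/2}.
\end{equation}
Hence the representation $f\mapsto[f(N_\eps)]$ is the functional calculus of a self-adjoint operator $\bn\geq0$.

The operators $a_\eps(\eta)g(N_\eps)=g(N_\eps+\eps)a_\eps(\eta)$ are uniformly bounded. By the commutation relations, their classes commute with each other, with their adjoints, and with $\bt$ and $\bn$. They thus define commuting normal operators $\bz(\eta)$, with $\bz(\eta)g(\bn)=[a_\eps(\eta)g(N_\eps)]$ and $|\bz(\eta)|^2\leq\|\eta\|^2\bn$.

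Let $(\eta_m)$ be an orthonormal basis of $\hh$. From $\sum_{m\leq M}a^\dagger_\eps(\eta_m)a_\eps(\eta_m)\leq N_\eps$ we get $\sum_m|\bz(\eta_m)|^2\leq\bn$. Identifying $\hh$ with $\ell^2$, the joint spectral measure of $\bt$, $\bn$ and the $\bz(\eta_m)$ is therefore carried by the stated set, and $\bz(\eta)=\bk{\eta}{\bz}$ by continuity. Finally, on sequences supported in $\{N_\eps\leq R\}$ the exponential series of $W_\eps(\eta)$ converges uniformly in $\eps$, which gives the last formula.
\end{proof}

Inserting a cutoff and using \eqref{eq:tail}, we obtain for regular sequences
\begin{equation}\label{eq:field}
\Lim\mean{\Phi_\eps}{\varphi_\eps(\eta)}{\Psi_\eps}=\mean{\bPhi}{2\Re\bk{\eta}{\bz}}{\bPsi},\qquad\mean{\bPsi}{\bn}{\bPsi}\leq\Lim\mean{\Psi_\eps}{N_\eps}{\Psi_\eps}.
\end{equation}

We now single out the part of $\bX$ in which the electron does not escape. Let $\mathbf M$ be the space constructed as above, but without the factor $\HH$ and with $N_\eps+1$ in place of $S_\eps$. The map $\psi\otimes[u_\eps]\mapsto[\psi\otimes u_\eps]$ identifies $\HH\otimes\mathbf M$ with a closed subspace $\bX_0\subset\bX$. Let $\bPi$ be the projection onto $\bX_0$. It commutes with $(\bt,\bz,\bn)$. A compact operator $\cA$ on $\HH$ acts on $\bX$ as $(\cA\otimes1)\bPi$, as one checks for operators of rank one.

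By the spectral theorem $\mathbf M=\bigoplus_iL^2(\varrho_i)$, where $(\bt,\bz,\bn)$ act by multiplication, and so $\bX_0=\bigoplus_iL^2(\varrho_i;\HH)$. Any measurable function $\mathcal F(t,z,n)$ with values in the operators on $\HH$ therefore defines an operator on $\bX_0$.

\begin{lemma}[State of the electron]\label{lem:state}
Let $\bPsi\in\bX$, and let $\varrho$ be the spectral measure of $(\bt,\bz,\bn)$ in $\bPsi$. There is a measurable family of operators $\gamma^0(t,z,n)\geq0$, with $\tr\gamma^0\leq1$, such that for every bounded $\mathcal F$
\begin{equation}\label{eq:gamma0}
\mean{\bPsi}{\mathcal F(\bt,\bz,\bn)\bPi}{\bPsi}=\int\tr(\mathcal F\gamma^0)\,\dd\varrho .
\end{equation}
\end{lemma}

\begin{proof}
Write $\bPi\bPsi=(\psi_i)_i$. At most countably many components are nonzero, and $\sum_i\|\psi_i\|^2\varrho_i\leq\varrho$. Define $\gamma^0$ by $\gamma^0\varrho=\sum_i|\psi_i\rangle\langle\psi_i|\,\varrho_i$.
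\end{proof}

\begin{remark}[Relatively compact operators]\label{rem:compact}
Suppose that $\mathcal B(\KK_0+1)^{-1/2}$ is compact. Then there are bounded operators $\cA_M$ of finite rank with $\|(\mathcal B-\cA_M)(\KK_0+1)^{-1/2}\|\to0$. For a regular sequence it follows that $[\mathcal B\Psi_\eps]=\lim_M\cA_M\bPsi$. In particular, $[\mathcal B\Psi_\eps]=0$ if $\bPi\bPsi=0$.

If instead $\bPi\bPsi=\bPsi$, then $\Psi_\eps$ is approximated, up to an error with arbitrarily small $\Lim$, by its image under a projection of finite rank in $\HH$. Formulas for the expectations of compact operators then extend to bounded ones.
\end{remark}

\section{The Microscopic Model}\label{sec:micro}

We first recall the estimates that define $H_\eps$. Split $\lambda_x=\lambda_x^{\leq\Lambda}+\lambda_x^{>\Lambda}$ according to the size of $|k|$. One has $\|\lambda_x^{\leq\Lambda}\|^2=4\pi\Lambda$, and for any bounded family $f_x\in\hh$,
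\begin{equation}\label{eq:low}
\|\varphi_\eps(f_x)\Psi\|\leq2\sup_x\|f_x\|\,\|(N_\eps+\eps)^{1/2}\Psi\| .
\end{equation}
Following \cite{LY}, write $\lambda^{>\Lambda}_x=\sum_{l=1}^3[-i\partial_l,\kappa_{l,x}]$, with $\kappa_{l,x}=-k_l|k|^{-2}\lambda_x^{>\Lambda}$. Since $\sum_l\|\kappa_{l,x}\|^2=4\pi/\Lambda$, we get for $c\in\mathbb C$
\begin{equation}\label{eq:high}
\big|\mean{\Phi}{\varphi_\eps(c\lambda_x^{>\Lambda})}{\Psi}\big|\leq\frac{C|c|}{\sqrt\Lambda}\Big(\|\nabla\Phi\|\,\|(N_\eps+\eps)^{1/2}\Psi\|+\|(N_\eps+\eps)^{1/2}\Phi\|\,\|\nabla\Psi\|\Big).
\end{equation}
Taking $\Lambda$ large, we see that $H_\eps$ is a closed form on the form domain of $S_\eps$, and that for some $c_0$
\begin{equation}\label{eq:equiv}
\tfrac12S_\eps\leq H_\eps+c_0\leq CS_\eps .
\end{equation}
Taking $\Lambda=1$, we find for every $\delta>0$
\begin{equation}\label{eq:small}
\varphi_\eps(\lambda_x)\geq\tfrac12\Delta-\delta-C(1+\delta^{-1})(N_\eps+\eps).
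\end{equation}

On the classical side, Plancherel's and Sobolev's inequalities give $\|\VV_z\|_6+\|\nabla\VV_z\|_2\leq C\|z\|$. Hence
\begin{equation}\label{eq:class}
\|\VV_z\psi\|\leq C\|z\|\,\|\psi\|^{1/2}\|\nabla\psi\|^{1/2},\qquad\|\sigma_\gamma\|\leq C\tr\big((\KK_0+1)\gamma\big),
\end{equation}
and $\VV_z(\KK_0+1)^{-1/2}$ is compact. So $\KK(z)$ is essentially self-adjoint on $C_c^\infty(\R^3)$, and it has no essential spectrum below $\Sigma$. Evaluating \eqref{eq:equiv} on coherent states yields
\begin{equation}\label{eq:coercive}
\KK(z)+\|z\|^2+c_0\geq\tfrac12\big(\KK_0+\|z\|^2+1\big).
\end{equation}

\begin{lemma}[Slow observables]\label{lem:comm}
Let $\eta\in\hh$, $s\in\R$ and $Y_\eps:=W_\eps(\eta)e^{isN_\eps}$. Then $Y_\eps$ and $Y_\eps^\dagger$ preserve regularity, and $Y_\eps^\dagger H_\eps Y_\eps=H_\eps+\eps D_\eps$ as forms, where
\begin{equation}\label{eq:D}
D_\eps=\varphi_\eps(ie^{-is\eps}\eta)+\VV_{i\eta}+\eps\|\eta\|^2+\varphi_\eps\big(\eps^{-1}(e^{-is\eps}-1)\lambda_x\big).
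\end{equation}
Moreover, $\|S_\eps^{-1/2}D_\eps S_\eps^{-1/2}\|\leq C(\|\eta\|+\|\eta\|^2+|s|)$, and for $g\in C_c^\infty(\R)$
\begin{equation}\label{eq:gN}
\|S_\eps^{-1/2}[H_\eps,g(N_\eps)]S_\eps^{-1/2}\|\leq C_g\,\eps .
\end{equation}
\end{lemma}

\begin{proof}
Use $W_\eps(\eta)^\dagger a_\eps(f)W_\eps(\eta)=a_\eps(f)+\bk{f}{i\eps\eta}$ and $e^{-isN_\eps}\varphi_\eps(f)e^{isN_\eps}=\varphi_\eps(e^{-is\eps}f)$. The bound on $D_\eps$ follows from \eqref{eq:low}, \eqref{eq:high} and \eqref{eq:class}. For \eqref{eq:gN}, take $\eta=0$ and integrate against the Fourier transform of $g$.
\end{proof}

By \eqref{eq:equiv}, the argument used for $N_\eps$ gives a self-adjoint operator $\bE\geq\frac12-c_0$ on $\bX$ with $[f(H_\eps)]=f(\bE)$ for all $f\in C_b(\R)$. Classes of regular sequences lie in the form domain of $\bE$. Conversely, if $\bPhi$ lies in this domain and $[\Theta_\eps]=(\bE+c_0)^{1/2}\bPhi$, then $\Phi_\eps=(H_\eps+c_0)^{-1/2}\Theta_\eps$ is a regular representative of $\bPhi$ with
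\begin{equation}\label{eq:rep}
\Lim\|S_\eps^{1/2}\Phi_\eps\|^2\leq2\mean{\bPhi}{\bE+c_0}{\bPhi}.
\end{equation}

\begin{proposition}[Limit of the Hamiltonian]\label{prop:E}
The operator $\bE$ has the following properties.
\begin{enumerate}[\rm(a)]
\item It commutes with $(\bt,\bz,\bn)$.
\item It commutes with $\bPi$, and $\bE=\KK(\bz)+\bn$ on $\bX_0$.
\item For a suitable constant $C_0$, the joint spectral measure of $(\bz,\bn,\bE)$ on $\bX_0^\perp$ gives no weight to the relatively open set
\[
\mathsf R:=\big\{(z,n,E):E-n<\Sigma-C_0(d+\sqrt d)\big\},\qquad d:=n-\|z\|^2\geq0 .
\]
In particular, $\bX_0=\bX$ if $\Sigma=+\infty$.
\end{enumerate}
\end{proposition}

\begin{proof}
(a) Let $R_\eps=(H_\eps+c_0)^{-1}$. By Lemma \ref{lem:comm},
\[
Y_\eps^\dagger R_\eps Y_\eps-R_\eps=-\eps\,Y_\eps^\dagger R_\eps Y_\eps D_\eps R_\eps
\]
has norm $O(\eps)$. The classes $[Y_\eps]$ generate the bounded Borel functions of $(\bz,\bn)$. Commutation with $\bt$ is obvious.

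(b) Let $\psi\in C_c^\infty(\R^3)$, and let $u_\eps$ be a bounded sequence supported in $\{N_\eps\leq R\}$, with class $\mathbf u\in\mathbf M$. We claim that, for every regular $\Phi_\eps$,
\begin{equation}\label{eq:formlim}
\Lim\mean{\Phi_\eps}{H_\eps}{\psi\otimes u_\eps}=\bk{\bPhi}{(\KK(\bz)+\bn)\,\psi\otimes\mathbf u}.
\end{equation}
Only the interaction needs an argument. The map $x\mapsto\lambda_x^{\leq\Lambda}\in\hh$ is continuous, so on the support of $\psi$ it is a uniform limit of finite sums $\sum_i\chi_i(x)\eta_i$ with real $\chi_i$. By \eqref{eq:low} and Lemma \ref{lem:var},
\[
[\varphi_\eps(\lambda_x^{\leq\Lambda})\,\psi\otimes u_\eps]=2\Re\bk{\bz}{\lambda_x^{\leq\Lambda}}\,\psi\otimes\mathbf u .
\]
As $\Lambda\to\infty$, the right side converges to $\VV_{\bz}\,\psi\otimes\mathbf u$, by \eqref{eq:class} and dominated convergence. The contribution of $\lambda_x^{>\Lambda}$ to the left side of \eqref{eq:formlim} is $O(\Lambda^{-1/2})$ by \eqref{eq:high}. This proves the claim.

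Choosing $\Phi_\eps=R_\eps\Theta_\eps$ in \eqref{eq:formlim}, with $[\Theta_\eps]\in\bX$ arbitrary, we obtain
\[
(\bE+c_0)^{-1}(\KK(\bz)+\bn+c_0)\,\psi\otimes\mathbf u=\psi\otimes\mathbf u .
\]
On each subspace $\{\bn\leq R\}$ the operator $\VV_\bz+\bn$ is infinitesimally bounded relative to $\KK_0$. Hence the vectors $\psi\otimes\mathbf u$ span a core for $\KK(\bz)+\bn$. It follows that $(\bE+c_0)^{-1}=(\KK(\bz)+\bn+c_0)^{-1}$ on $\bX_0$, which gives (b).

(c) Let $\bPhi=[\Theta_\eps]\in\bX_0^\perp$ have bounded spectral support for $\bn$ and $\bE$. Choose real $f,g\in C_c^\infty(\R)$ equal to one on these supports. Then $\Phi_\eps=f(N_\eps)g(H_\eps)\Theta_\eps$ is a regular representative of $\bPhi$, and by \eqref{eq:gN}
\[
\Lim\mean{\Phi_\eps}{H_\eps}{\Phi_\eps}=\Lim\bk{f(N_\eps)\Phi_\eps}{H_\eps g(H_\eps)\Theta_\eps}=\mean{\bPhi}{\bE}{\bPhi}.
\]
For $\zeta\in\hh$, conjugate \eqref{eq:small} with the Weyl operator that shifts $a_\eps$ by $-\zeta$. This gives
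\[
H_\eps-N_\eps\geq U+\VV_\zeta-\delta-C(1+\delta^{-1})\big(N_\eps-\varphi_\eps(\zeta)+\|\zeta\|^2+\eps\big).
\]
We take the expectation in $\Phi_\eps$, on which $N_\eps$ is bounded. By Remark \ref{rem:compact}, $[\VV_\zeta\Phi_\eps]=0$ and $[\one_{\{|x|\leq R\}}\Phi_\eps]=0$ for all $R$. Hence $\Lim\mean{\Phi_\eps}{U}{\Phi_\eps}\geq\Sigma\|\bPhi\|^2$. If $\Sigma=+\infty$, this forces $\bPhi=0$. Otherwise, since $\bPhi$ may be taken in the spectral subspace of any bounded Borel set,
\[
E-n\geq\Sigma-\delta-C(1+\delta^{-1})\big(d+\|z-\zeta\|^2\big)
\]
almost everywhere for the spectral measure on $\bX_0^\perp$. It remains to optimize over a countable dense set of pairs $(\zeta,\delta)$.
\end{proof}

\begin{corollary}[Born rule]\label{cor:born}
Let $\vartheta$ be a Dirac mass, and let $\Psi_\eps$ be a regular sequence of unit vectors with $\bPi\bPsi=\bPsi$. Let $\nn$ be the $z$-marginal of the measure $\gamma^0\varrho$ of Lemma \ref{lem:state}. Then
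\[
\Lim\mean{\Psi_\eps}{\cA\otimes W_\eps(\eta)}{\Psi_\eps}=\tr\big(\cA\,\widehat\nn(\eta)\big)
\]
for all bounded $\cA$. In the state $\bPsi$, the variable $\bz$ has law $\mu_\nn$. Given $\bz=z$, the law of $\bE-\bn$ is the spectral measure of $\KK(z)$ in the state $\gamma_\nn(z)$.
\end{corollary}

\begin{proof}
Apply \eqref{eq:gamma0} to $\mathcal F=\cA\,e^{2i\Re\bk{\eta}{z}}$ and to $\mathcal F=F(z)f(\KK(z))$, and use Remark \ref{rem:compact} and Proposition \ref{prop:E}(b).
\end{proof}

\section{The Limit of Time Evolved States}\label{sec:limit}

From now on \eqref{A1} is assumed. Let $\Psi_\eps\in\HH\otimes\FF\otimes\ell^2$ be a purification of $\Gamma_\eps$, and let $\Psi_\eps(t)=e^{-itH_\eps/\eps}\Psi_\eps$. By \eqref{eq:equiv}, $\|S_\eps^{1/2}\Psi_\eps(t)\|\leq C$ for all $t$. We write $X=(z,n,E)$ and consider two kinds of measures:
\begin{itemize}
\item the law $\pi_t$ of $(\bz,\bn,\bE)$ in $\bPsi_t:=[\Psi_\eps(t)]$, with $\vartheta=\delta_t$;
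\item the law $\pi$ of $(\bt,\bz,\bn,\bE)$ in $\bPsi:=[\Psi_\eps(\cdot)]$, with $\vartheta$ the Lebesgue measure.
\end{itemize}
They satisfy $\int(n+E+c_0)\,\dd\pi_t\leq C$. Using the real coordinates of $z$ in a fixed orthonormal basis, we also regard them as measures in the variable $X\in\R^{\mathbb N}$.

For $\eta\in\hh$ and $s,r\in\R$, set
\[
F_{\eta,s,r}(X):=e^{2i\Re\bk{\eta}{z}+isn+irE},\qquad G_\eps(t):=\bk{e^{-irH_\eps}\Psi_\eps(t)}{Y_\eps\Psi_\eps(t)} .
\]
Then $\Lim G_\eps(t)=\int F_{\eta,s,r}\,\dd\pi_t$, and Lemma \ref{lem:comm} gives
\begin{equation}\label{eq:Gprime}
G_\eps'(t)=i\,\mean{Y_\eps^\dagger e^{-irH_\eps}\Psi_\eps(t)}{D_\eps}{\Psi_\eps(t)} .
\end{equation}
The right side is bounded uniformly in $\eps$ and $t$. Hence $G_\eps$ converges uniformly on $[0,T]$ along the ultrafilter. It follows that $\pi_t$ is weakly continuous on $\R^{\mathbb N}$ and that $\pi=\dd t\otimes\pi_t$.

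\begin{proposition}[The electron follows the field]\label{prop:gamma}
There is a Borel family of operators $\gamma(t,X)\geq0$ such that, for all bounded Borel functions $F(t,X)$ and all compact $\cA$,
\begin{equation}\label{eq:gamma}
\mean{\bPsi}{F(\bt,\bz,\bn,\bE)\,\cA}{\bPsi}=\int F\,\tr(\cA\gamma)\,\dd\pi .
\end{equation}
Moreover, $\pi$-almost everywhere,
\begin{equation}\label{eq:eigen}
\Ran\gamma\subset\ker\big(\KK(z)+n-E\big),\qquad\tr\gamma\leq1,\qquad\tr\gamma=1\ \text{ if }X\in\mathsf R,
\end{equation}
and $\tr\big((\KK_0+1)\gamma\big)\leq2(E+c_0)$.
\end{proposition}

\begin{proof}
Let $\varrho$ and $\gamma^0$ be associated with $\bPsi$ by Lemma \ref{lem:state}. Since $e^{-irH_\eps}\Psi_\eps(t)=\Psi_\eps(t+\eps r)$, for $\chi\in C_c^1(0,T)$ the quantity
\[
\int\dd t\,\chi(t)\,\mean{e^{-irH_\eps}\Psi_\eps(t)}{\cA\otimes Y_\eps}{e^{-irH_\eps}\Psi_\eps(t)}
\]
differs by $O(\eps)$ from its value at $r=0$. By Proposition \ref{prop:E}(b) and \eqref{eq:gamma0}, this implies
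\[
e^{-ir\KK(z)}\gamma^0e^{ir\KK(z)}=\gamma^0\qquad\varrho\text{-almost everywhere}.
\]
Taking $r$ rational and using continuity, we conclude that $\gamma^0$ commutes with $\KK(z)$. Therefore
\[
\nn(B):=\int\gamma^0(t,z,n)\,\one_B\big(t,z,n,\KK(z)+n\big)\,\dd\varrho
\]
defines a measure on the variables $(t,X)$ with values in the \emph{positive} trace class operators. Its trace is $\tr\nn(B)=\|\one_B\bPi\bPsi\|^2\leq\pi(B)$. By Proposition \ref{prop:E}(c), equality holds for $B\subset[0,T]\times\mathsf R$. The Radon-Nikod\'ym theorem for such measures \cite[\S2]{CFO} gives $\dd\nn=\gamma\,\dd\pi$, where $\tr\gamma$ has the stated properties. Formula \eqref{eq:gamma} is \eqref{eq:gamma0} with $\mathcal F=F(t,z,n,\KK(z)+n)\cA$.

By the definition of $\nn$,
\[
\int_B(\KK(z)+n+c_0)^{-1}\,\dd\nn=\int_B(E+c_0)^{-1}\,\dd\nn
\]
for all $B$. This proves the inclusion in \eqref{eq:eigen}. The last bound follows from this inclusion, from \eqref{eq:coercive} and from $\|z\|^2\leq n$.
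\end{proof}

By \eqref{eq:class}, the vector field $b(t,X):=-i(z+\sigma_{\gamma(t,X)})$ belongs to $L^1(\pi;\hh)$.

\begin{proposition}[Transport equation]\label{prop:transport}
There is a real function $v\in L^1(\pi)$ such that
\begin{equation}\label{eq:transport}
\int\Big[\chi'F+\chi\big(\mathrm D_zF\cdot b+v\,\partial_nF\big)\Big]\dd\pi=0
\end{equation}
for all $\chi\in C_c^1(0,T)$ and all bounded $C^1$ functions $F(X)$ of finitely many coordinates with bounded gradient.
\end{proposition}

\begin{proof}
We first construct $v$. For regular $\Phi_\eps$, let
\[
\ell(\bPhi):=\Lim\mean{\Phi_\eps}{\varphi_\eps(-i\lambda_x)}{\Psi_\eps(\cdot)} .
\]
This depends only on the class $\bPhi$. Indeed, if $\bPhi=0$, then $\lambda_x^{\leq\Lambda}$ does not contribute by \eqref{eq:low}, and $\lambda_x^{>\Lambda}$ contributes $O(\Lambda^{-1/2})$ by \eqref{eq:high}. Using the representative \eqref{eq:rep}, we find for every bounded Borel function $F(t,X)$
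\[
|\ell(\overline F\bPsi)|^2\leq C\int|F|^2(E+c_0)\,\dd\pi .
\]
By the Riesz lemma, $\ell(\overline F\bPsi)=\int Fv\,\dd\pi$, where $v/(E+c_0)\in L^2\big((E+c_0)\pi\big)$. In particular, $v\in L^1(\pi)$.

Now multiply \eqref{eq:Gprime} by a real $\chi$, integrate, and take $\Lim$. The sequence $\chi Y_\eps^\dagger e^{-irH_\eps}\Psi_\eps(\cdot)$ is regular, with class $\overline{\chi F_{\eta,s,r}}\,\bPsi$. We treat the terms of \eqref{eq:D} in turn:
\begin{itemize}
\item the first gives $\int\chi F_{\eta,s,r}\,2\Re\bk{i\eta}{z}\,\dd\pi$, by \eqref{eq:field};
\item the second gives $\int\chi F_{\eta,s,r}\tr(\gamma\VV_{i\eta})\,\dd\pi$, by Remark \ref{rem:compact}, \eqref{eq:gamma} and the bound on $\tr((\KK_0+1)\gamma)$;
\item the third vanishes in the limit;
\item the fourth gives $s\int\chi F_{\eta,s,r}\,v\,\dd\pi$, since $\eps^{-1}(e^{-is\eps}-1)\to-is$.
\end{itemize}
As $2\Re\bk{i\eta}{z}+\tr(\gamma\VV_{i\eta})=2\Re\bk{\eta}{b}$, this is \eqref{eq:transport} for $F=F_{\eta,s,r}$. By Fourier inversion the equation holds for smooth compactly supported functions of finitely many coordinates. By truncation and mollification it holds for the stated class. Testing with real $F$ and taking real parts, we may replace $v$ by $\Re\,v$.
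\end{proof}

We use the superposition principle in the following form \cite[Theorem 7.1]{AT}. Let $(\pi_t)_{t\in[0,T]}$ be a weakly continuous family of probability measures on $\R^{\mathbb N}$. Assume that it solves, against bounded cylindrical $C^1$ functions with bounded gradient, the continuity equation for a Borel vector field $c$ each of whose components is in $L^1(\dd t\otimes\pi_t)$. Then there is a probability measure on $C([0,T];\R^{\mathbb N})$ with marginals $\pi_t$, concentrated on curves whose coordinates are absolutely continuous and satisfy $\dot X=c(t,X)$ almost everywhere.

\begin{corollary}[Trajectories]\label{cor:traj}
There is a probability measure $\mathbb P$ on continuous curves $X(t)=(z(t),n(t),E)$ in $\hh\times\R^2$, with constant $E$, such that $X(t)$ has law $\pi_t$. For $\mathbb P$-almost every curve, $z$ is absolutely continuous in $\hh$ and $\|z(t)\|^2\leq n(t)$. Moreover, for almost every $t$, the operator $\gamma(t):=\gamma(t,X(t))$ satisfies \eqref{eq:eigen} and
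\begin{equation}\label{eq:traj}
i\dot z(t)=z(t)+\sigma_{\gamma(t)} .
\end{equation}
\end{corollary}

\begin{proof}
Apply the superposition principle with $c=(b,v,0)$. By Fubini's theorem, almost every curve avoids a given $\pi$-null set for almost every $t$, and $b(t,X(t))$ is integrable in $\hh$ along it. Since $z(0)\in\hh$ almost surely, $z(t)=z(0)+\int_0^tb$ holds in $\hh$. The inequality $\|z\|^2\leq n$ extends to all $t$ by continuity.
\end{proof}

\section{Uniqueness of Trajectories and Avoidance of Crossings}\label{sec:unique}

\subsection{Uniqueness away from Crossings}

\begin{lemma}[Adiabatic flows]\label{lem:flow}
The flow $\phi^j_t$ is well defined and conserves $\mathscr E_j$. If $0<\tau_j(z)<\infty$, then $\phi^j_t(z)$ converges, as $t\uparrow\tau_j(z)$, to a point $z_*\notin\mathsf O_j$ with $e_j(z_*)\leq\mathscr E_j(z)$.
\end{lemma}

\begin{proof}
By \eqref{eq:class}, the min-max values are continuous on $\hh$. By analytic perturbation theory, $e_j$ and $\sigma_j$ are real analytic on $\mathsf O_j$, and
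\begin{equation}\label{eq:HF}
\mathrm De_j(z)\cdot\zeta=\tr(\PP_j(z)\VV_\zeta)=2\Re\bk{\zeta}{\sigma_j(z)} .
\end{equation}
Hence \eqref{eq:flow} has a local flow, and $\frac{\dd}{\dd t}\mathscr E_j=2\Re\bk{\dot z}{z+\sigma_j}=0$. By \eqref{eq:coercive} and \eqref{eq:class}, the velocity is bounded in terms of $\mathscr E_j$, so the limit $z_*$ exists. If it belonged to $\mathsf O_j$, the solution could be continued.
\end{proof}

\begin{proposition}[Uniqueness]\label{prop:unique}
Let $X(t)$ be a curve with the properties listed in Corollary \ref{cor:traj}. Assume that $z(0)\in\mathsf O_j$ and $E-n(0)=e_j(z(0))$. If $\Sigma<+\infty$, assume also that $n(0)=\|z(0)\|^2$. Then, for all $t\in[0,T]$ with $t<\tau_j(z(0))$,
\begin{equation}\label{eq:onlevel}
z(t)=\phi^j_t(z(0)),\qquad E-n(t)=e_j(z(t)),
\end{equation}
and $X(t)\in\mathsf R$. For almost all such $t$, $\gamma(t)=\PP_j(z(t))$.
\end{proposition}

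\begin{proof}
Suppose that \eqref{eq:onlevel} holds on $[0,t_0]$, with $t_0<\tau_j(z(0))$. On this interval the defect
\[
n(t)-\|z(t)\|^2=E-\mathscr E_j(z(t))
\]
is constant. If $\Sigma<+\infty$ it vanishes, and $E-n(t)<\Sigma$. So in all cases $X(t)\in\mathsf R$ on $[0,t_0]$.

Choose an open interval $I$ containing $e_j(z(t_0))$ such that, for $z$ near $z(t_0)$, the spectrum of $\KK(z)$ in $I$ consists only of the simple eigenvalue $e_j(z)$. By continuity, $X(t)\in\mathsf R$ and $E-n(t)\in I$ for $t$ near $t_0$. For almost every such $t$, \eqref{eq:eigen} then forces $E-n(t)=e_j(z(t))$ and $\gamma(t)=\PP_j(z(t))$. Thus \eqref{eq:traj} reduces to \eqref{eq:flow}, and \eqref{eq:onlevel} extends beyond $t_0$. Since \eqref{eq:onlevel} is a closed condition, the claim follows.
\end{proof}

\subsection{A Quasi-Invariant Gaussian Measure}

The main point is that all forces lie in the range of a single trace class operator.

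\begin{lemma}[Regularity of the force]\label{lem:Q}
There is an injective, positive, trace class operator $Q$ on $\hh$ with the following property. If $e_j(z_0)<\Sigma$, then $\|Q^{-1}\sigma_\psi\|$ is bounded uniformly over all $z$ in a neighborhood of $z_0$ and all normalized real eigenfunctions $\psi$ of $\KK(z)$ with eigenvalue $e_j(z)$.
\end{lemma}

\begin{proof}
Let $\mathscr Y$ be the Hilbert space with norm $\|\rho\|_{\mathscr Y}^2=\sum_{|\beta|\leq3}\|\langle x\rangle^4\partial^\beta\rho\|_2^2$, and define $A:\mathscr Y\to\hh$ by
\[
(A\rho)(k)=|k|^{-1}\int\rho(x)e^{-ik\cdot x}\dd x .
\]
With $q(k)=\sum_{|\beta|\leq3}k^{2\beta}$, we have
\[
A\rho=\sum_{|\beta|\leq3}\frac{k^\beta}{|k|\,q(k)}\int\dd x\;e^{-ik\cdot x}\,\langle x\rangle^{-4}\,\big[\langle x\rangle^4(-i\partial)^\beta\rho\big].
\]
An operator $f(-i\nabla)g(x)$ on $L^2(\R^3)$ is trace class if $\langle\cdot\rangle^2f$ and $\langle\cdot\rangle^2g$ are in $L^2$ \cite[Theorem XI.21]{RS}. Since $|k^\beta/q(k)|\leq C\langle k\rangle^{-3}$, it follows that $A$ is trace class. Its range is dense. Hence $Q:=(AA^\dagger)^{1/2}$ is injective and trace class, and $\|Q^{-1}A\rho\|\leq\|\rho\|_{\mathscr Y}$. As $\sigma_\psi=A\psi^2$, it remains to bound $\|\psi^2\|_{\mathscr Y}$.

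Fix $\kappa>0$ with $e_j(z_0)+4\kappa^2<\Sigma$. For $R$ large and $z$ near $z_0$, we have $e_j(z)\leq e_j(z_0)+\kappa^2$, we have $U\geq e_j(z_0)+4\kappa^2$ on $\{|x|\geq R\}$, and
\[
|\VV_z|\one_{\{|x|\geq R\}}\leq-\tfrac12\Delta+\kappa^2 .
\]
By \eqref{eq:coercive}, $\|\psi\|_{H^1}\leq C$. For $\theta=\kappa\min(|x|,L)$ and $u=e^\theta\psi$, Agmon's identity gives
\[
0=\mean{u}{\KK(z)-e_j(z)-|\nabla\theta|^2}{u}\geq\tfrac12\|\nabla u\|^2+\kappa^2\|u\|^2-C,
\]
where $C$ accounts for the region $|x|\leq R$ and does not depend on $L$. So $e^{\kappa|x|}\psi$ is bounded in $H^1$.

On any ball of radius between one and three, $\|\VV_z\psi\|_{L^2}\leq C\|\psi\|_{H^1}$ and $\|\VV_z\psi\|_{H^1}\leq C\|\psi\|_{H^2}$, because $\VV_z\in L^6$ and $\nabla\VV_z\in L^2$. Applying interior elliptic regularity twice to $\Delta\psi=(U+\VV_z-e_j)\psi$, we get
\[
\|\psi\|_{H^3(B_1(y))}\leq C\langle y\rangle^{2p}e^{-\kappa|y|}.
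\]
Since $H^3(B_1)$ is an algebra, $\|\psi^2\|_{\mathscr Y}\leq C$.
\end{proof}

Fix $j$, a point $a\in\hh$ and $s>0$. Let $\nu_0$ be the centered complex Gaussian measure with covariance $sQ$. It is invariant under $w\mapsto e^{it}w$. Let $P_M$ be the projection onto the first $M$ eigenvectors of $Q$. Under $\nu_0$, the variable $P_Mw$ is independent of $(1-P_M)w$ and has density proportional to $\exp(-s^{-1}\bk{w}{Q^{-1}P_Mw})$.

For $R\in\mathbb N$, let $\mathsf G_R$ be the interior of the set of those $z$ for which $\|z\|<R$, $e_j(z)<\Sigma$, and $\|Q^{-1}\sigma_\psi\|\leq R$ for all $\psi$ as in Lemma \ref{lem:Q}. These open sets increase to $\{e_j<\Sigma\}$. Writing $\phi^j_t(a+w)=e^{-it}(a+w_t)$, equation \eqref{eq:flow} becomes
\[
\dot w_t=\beta(t,w_t),\qquad\beta(t,w):=-ie^{it}\sigma_j\big(e^{-it}(a+w)\big).
\]
Let $\Omega_t$ be the open set of those $w$ for which $\tau_j(a+w)>t$ and the trajectory of $a+w$ stays in $\mathsf G_R$ during $[0,t]$.

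\begin{lemma}[Quasi-invariance]\label{lem:quasi}
There is $C=C(R,a,s)$ such that, for all $t\geq0$ and all open sets $\mathsf D\subset\hh$,
\[
\nu_0\{w\in\Omega_t:w_t\in\mathsf D\}\leq e^{Ct}\nu_0(\mathsf D).
\]
\end{lemma}

\begin{proof}
Let $w^M_t$ solve $\dot w^M_t=P_M\beta(t,w^M_t)$ with $w^M_0=w$. Let $\Omega_t^M$ be the set of those $w$ for which $e^{-it'}(a+w^M_{t'})$ stays in $\mathsf G_R\cap\mathsf O_j$ for $t'\in[0,t]$.

The component $(1-P_M)w^M_t$ is constant. For each value of it, \eqref{eq:HF} shows that the equation for $P_Mw^M_t\in\mathbb C^M$ is Hamiltonian, with Hamiltonian $e_j(e^{-it}(a+w))$. Its local flow therefore preserves the Lebesgue measure. Along the flow, the logarithm of the Gaussian density changes at a rate at most
\[
2s^{-1}\big|\bk{P_Mw^M_t}{Q^{-1}\beta}\big|\leq2s^{-1}(R+\|a\|)R=:C .
\]
Hence $\nu_0\{w\in\Omega_t^M:w^M_t\in\mathsf D\}\leq e^{Ct}\nu_0(\mathsf D)$.

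If $w\in\Omega_t$, its trajectory is compact, $\beta$ is Lipschitz near it, and $P_M\beta\to\beta$ uniformly along it. By Gronwall's lemma, $w\in\Omega_t^M$ for large $M$, and $w_t^M\to w_t$. Fatou's lemma concludes the proof.
\end{proof}

\subsection{The Size of the Crossing Set}

We use the unique continuation theorem of \cite{JK}: an eigenfunction of a Schr\"odinger operator on $\R^3$ with potential in $L^{3/2}_{\rm loc}$ cannot vanish on a nonempty open set. The eigenfunctions of $\KK(z)$ are in $H^2_{\rm loc}$, hence continuous. Consequently, the product of two of them is never identically zero.

\begin{lemma}[Codimension two]\label{lem:codim}
The set of those $z$ for which $e_j(z)<\Sigma$ is a multiple eigenvalue is covered by countably many sets $\{z\in\mathsf U:F(z)=0\}$. Here $\mathsf U$ is an open ball, $F:\mathsf U\to\R^2$ is Lipschitz, and for all $\delta>0$
\begin{equation}\label{eq:smallball}
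\sup_{a'\in\hh}\nu_0\big\{w:a'+w\in\mathsf U,\ |F(a'+w)|<\delta\big\}\leq C_F\,\delta^2 .
\end{equation}
\end{lemma}

\begin{proof}
Since $\hh$ is separable, it suffices to fix the multiplicity $m\geq2$ and to cover, near each of its points $z_0$, the set where $e_j$ has multiplicity exactly $m$.

For $z$ in a small ball $\mathsf U$ around $z_0$, the operator $\KK(z)$ has exactly $m$ eigenvalues near $e_j(z_0)$, and $e_j(z)$ is one of them. The corresponding spectral subspace has a real orthonormal basis $\psi_1(z),\dots,\psi_m(z)$ depending analytically on $z$. Set
\[
M_{kl}(z)=\mean{\psi_k(z)}{\KK(z)}{\psi_l(z)},\qquad F=(M_{11}-M_{22},\,2M_{12}).
\]
If $e_j(z)$ has multiplicity $m$, then $M(z)$ is a multiple of the identity, and $F(z)=0$. With $\psi_k=\psi_k(z_0)$,
\[
\mathrm DF(z_0)\cdot\zeta=\Big(\int\VV_\zeta(\psi_1^2-\psi_2^2),\ 2\int\VV_\zeta\psi_1\psi_2\Big).
\]
The potentials $\VV_\zeta$ include all real functions in $C_c^\infty(\R^3)$. If $\mathrm DF(z_0)$ were not onto, a nontrivial real combination of $\psi_1^2-\psi_2^2$ and $\psi_1\psi_2$ would vanish identically. Such a combination is the product of two nonzero linear combinations of $\psi_1$ and $\psi_2$, and this contradicts unique continuation.

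Hence, for some $M$, there is a real plane in $\Ran P_M$ on which $\mathrm DF(z_0)$ is invertible. After shrinking $\mathsf U$, the map $F$ is Lipschitz, and $|F(z)-F(z')|\geq c\|z-z'\|$ whenever $z,z'\in\mathsf U$ differ by a vector of this plane. Each slice, parallel to the plane, of the set in \eqref{eq:smallball} then has diameter at most $2\delta/c$. The conditional laws of $\nu_0$ on these slices are Gaussian with a fixed nondegenerate covariance. This gives \eqref{eq:smallball}.
\end{proof}

\section{Putting It All Together}\label{sec:final}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Fix $T>0$ and an ultrafilter, and let $\mathbb P$ be the measure of Corollary \ref{cor:traj}.

We first identify the initial law. We have $\bPi\bPsi_0=\bPsi_0$. This follows from Proposition \ref{prop:E}(c) if $\Sigma=+\infty$, and from $\|\bPi\bPsi_0\|^2=\mu_\mm(\hh)=1$ otherwise. Comparing Fourier transforms, the measure $\nn$ of Corollary \ref{cor:born} is $\mm$. So $z(0)$ has law $\mu_\mm$, and the conditional law of $E-n(0)$ is the spectral measure of $\KK(z(0))$ in $\gamma_\mm(z(0))$. If $\Sigma<+\infty$, then \eqref{eq:field} and \eqref{A2} give
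\[
\int n\,\dd\pi_0\leq\Lim\Tr(\Gamma_\eps N_\eps)=\int\|z\|^2\,\dd\pi_0 ,
\]
so that $n(0)=\|z(0)\|^2$ almost surely.

For $t\in[0,T]$, consider the events
\[
A^j_t:=\big\{\tau_j(z(0))>t,\ \ E-n(0)=e_j(z(0))\big\}.
\]
They are disjoint for different $j$. The law of $z(0)$ restricted to $A^j_t$ is $\one_{\{\tau_j>t\}}\tr(\PP_j\gamma_\mm)\mu_\mm$. By Proposition \ref{prop:unique}, the law of $z(t)$ restricted to $A_t^j$ is $\mu^j_t$. Hence the $z$-marginal of $\pi_t$ dominates $\sum_j\mu^j_t$. This marginal has Fourier transform $\Lim\Tr(\Gamma_\eps(t)W_\eps(\eta))$. Choosing the ultrafilter on the sequence that defines $\mu$, we obtain \eqref{eq:lower}.

Assume now that $\sum_j\mu^j_T(\hh)=1$. Then the events $A^j_T$ exhaust $\mathbb P$, and the $z$-marginal of $\pi_t$ equals $\sum_j\mu^j_t$ for $t\leq T$. As this does not depend on the ultrafilter, (i) follows.

By Proposition \ref{prop:unique}, $\pi_t(\mathsf R)=1$ for all $t\leq T$. So $\bPi\bPsi=\bPsi$ and $\bPi\bPsi_t=\bPsi_t$, by Proposition \ref{prop:E}(c). For continuous $\chi$ and compact $\cA$, formula \eqref{eq:gamma} shows that $\Lim$ of the left side of (ii) equals
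\[
\int\dd\mathbb P\int_0^T\dd t\,\chi(t)\,e^{2i\Re\bk{\eta}{z(t)}}\tr\big(\cA\gamma(t)\big).
\]
On $A_T^j$ we have $\gamma(t)=\PP_j(z(t))$ for almost every $t$, so this is the right side of (ii). The extension to bounded $\cA$ follows from Remark \ref{rem:compact}, and that to $\chi\in L^1$ by density.

For (iii), apply Corollary \ref{cor:born} to $\bPsi_t$, and call $\nn$ the resulting measure. Under $\pi_t$, the pair $(z,E-n)$ has law $\sum_j\dd\mu^j_t(z)\,\delta_{e_j(z)}$. If the $\mu^j_t$ are mutually singular, then for $\mu_t^j$-almost every $z$ the spectral measure of $\KK(z)$ in $\gamma_\nn(z)$ is $\delta_{e_j(z)}$. Since $e_j(z)$ is simple, $\gamma_\nn(z)=\PP_j(z)$. Thus $\nn=\mm_t$ for every ultrafilter.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:through}]
Take the ultrafilter on the given sequence, and set $e(t)=E-n(t)$ in Corollary \ref{cor:traj}. Since $\Sigma=+\infty$, the set $\mathsf R$ is the whole space, and $\tr\gamma(t)=1$. The initial law was identified in the previous proof.
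\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:cross}]
A ground state eigenvalue of a Schr\"odinger operator is simple, so $\mathsf Z_1=\varnothing$. The function $\tau_j$ is lower semicontinuous, and the endpoint $z_*$ is a pointwise limit of Borel functions of $z$. Hence $\mathsf Z_j$ is Borel.

We must show that $\nu_0\{w:a+w\in\mathsf Z_j\}=0$. Letting $\delta\to0$ in \eqref{eq:smallball}, we see that almost no trajectory starts at a crossing. A trajectory that ends at a crossing forms, together with its endpoint, a compact subset of $\{e_j<\Sigma\}$. It is therefore contained in some $\mathsf G_R$. By countable additivity, we may fix $R$, $T$ and a pair $(\mathsf U,F)$ from Lemma \ref{lem:codim}, and consider only the set $\mathsf B$ of those $w$ for which
\begin{itemize}
\item $0<\tau_j(a+w)\leq T$, and the trajectory of $a+w$ stays in $\mathsf G_R$;
\item its endpoint satisfies $z_*\in\mathsf U$ and $F(z_*)=0$.
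\end{itemize}
The velocity is bounded on $\mathsf G_R$ and $F$ is Lipschitz. So there is a constant $L$ such that, for $w\in\mathsf B$ and all sufficiently small $\delta$, the point $w_t$ lies in the open set
\[
\mathsf D_{t,\delta}:=\big\{w':e^{-it}(a+w')\in\mathsf U,\ |F(e^{-it}(a+w'))|<L\delta\big\}
\]
for all $t\in(\tau_j-\delta,\tau_j)$. By \eqref{eq:smallball} and phase invariance, $\nu_0(\mathsf D_{t,\delta})\leq C\delta^2$ uniformly in $t$. Fatou's lemma along a sequence $\delta\to0$ and Lemma \ref{lem:quasi} now give
\[
\nu_0(\mathsf B)\leq\liminf_{\delta\to0}\frac1\delta\int_0^T\dd t\;\nu_0\{w\in\Omega_t:w_t\in\mathsf D_{t,\delta}\}\leq\liminf_{\delta\to0}\,CTe^{CT}\delta=0 .
\]
The complement of $\mathsf Z$ is dense because $\nu_0$ has full support. The statement on convolutions follows from Fubini's theorem.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:global}]
Let $\mathscr E_j(z)<\Sigma$ and $z\notin\mathsf Z_j$. Then $z\in\mathsf O_j$. Moreover $\tau_j(z)=\infty$, since by Lemma \ref{lem:flow} an endpoint would have $e_j(z_*)<\Sigma$ and would thus be a crossing. Under either hypothesis, $\gamma_\mm(z)$ is carried by such levels for almost every $z$. Hence $\sum_j\mu^j_T(\hh)=\mu_\mm(\hh)=1$ for all $T$.
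\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:product}]
Here $\mm=|\psi\rangle\langle\psi|\,\delta_z$, and \eqref{A1} and \eqref{A2} hold. Theorem \ref{thm:main}(i) gives the Wigner measure.

We may take the $\psi_j$ real. If $\sigma_j(z)=\sigma_k(z)$, then $\psi_j^2=\psi_k^2$, so that $\psi_j=\pm\psi_k\neq0$ on some ball. The eigenvalue equations then give $e_j(z)=e_k(z)$, that is, $j=k$. The trajectories $\phi^j_t(z)$ therefore have different initial velocities, and they are distinct for small $t>0$.

If $|J|\geq2$, the Fourier transform of the Wigner measure at such a time has modulus less than one at some $\eta$. In any coherent state, on the other hand, the expectation of $W_\eps(\eta)$ has modulus $e^{-\eps\|\eta\|^2/2}$, which tends to one.
\end{proof}

\end{document}
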